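\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\PSS}{\mathrm{PSS}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{rem*}{Remark}
\newtheorem*{warn*}{Warning}

\title{On the Conley conjecture for intersections of quadrics}
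\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a smooth complete intersection of two or more quadrics has infinitely many periodic points. The proof covers all multidegrees at once: projective spaces and quadrics are the only complete intersections on which the Conley conjecture fails.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
A closed symplectic manifold satisfies the \textit{Conley conjecture} if each of its Hamiltonian diffeomorphisms has infinitely many periodic points.
Hingston \cite{Hin} proved this for tori and Ginzburg \cite{Gin} for aspherical manifolds. It is now known for Calabi--Yau and negative monotone manifolds as well, see \cite{GG3} and the references there.
These results say nothing about Fano manifolds, some of which are counterexamples: a generic element of a torus acting with isolated fixed points has finitely many periodic points.
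The problem is to decide which Fano manifolds are exceptional in this way.

The closest earlier results are of two kinds.
Shelukhin \cite{Sh1} proved that, when quantum cohomology is semisimple, a map with more fixed points than the homological minimum has infinitely many periodic points.
Maps realizing the minimum for all their iterates, called pseudo-rotations, are obstructed by quantum Steenrod operations \cite{Sh2,CGG,BSWX}. Seidel and Wilkins \cite{SW} exclude them in this way on the cubic surface.

In this paper, we solve the problem for complete intersections, equipped with the Fubini--Study form. No non-degeneracy assumption is made.

\begin{thm*}[see Theorem \ref{main}]
Every Hamiltonian diffeomorphism of a smooth complete intersection of two or more quadrics, of positive dimension, has infinitely many periodic points.
More generally, a smooth complete intersection of positive dimension satisfies the Conley conjecture if and only if it is neither a projective space nor a quadric.
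\end{thm*}

The quantum cohomology of these manifolds is not semisimple, and our obstruction comes from its nilpotent block.
Suppose that $\varphi$ has finitely many periodic points.
We first equip the $\ZZ/p$-equivariant Floer complexes of its iterates with a connection. The exponents of the quantum connection on the nilpotent block are not integers, and this forces $\varphi$ to be a pseudo-rotation (Theorem \ref{perfect}).
We then bound the spectral invariant of the socle of the block, and we show that the bound is incompatible with the growth of Conley--Zehnder indices.

The existence of such a connection was proposed by Seidel \cite{Sei}, and our construction follows \cite{Sei,SW}.
The augmented action is due to Ginzburg and G\"urel \cite{GG1}.
Passing from a bound on the spectral norm to a pseudo-rotation is the method of \cite{Sh1}, and comparing Steenrod operations with spectral invariants is that of \cite{Sh2}.
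Katz's regularity theorem \cite{Katz} was applied to quantum connections by Chen \cite{Chen}.

\begin{rem*}
Intersections of quadrics are the critical case. If one of the equations has degree $d\geq 3$, the number $1/2$ in Proposition \ref{bound} can be replaced with $1/d$, and a contradiction follows from the values of the action alone. When all the degrees are $2$, we only obtain the bound that is satisfied by the rotations of a single quadric. The two cases are told apart by the index computation of Section \ref{last}.
\end{rem*}

\begin{warn*}
We vary both a prime $p$ and an order of iteration $k$. The letter $C$ denotes constants that depend on neither. In contrast, the meaning of `$k$ is large' is allowed to depend on $p$.
\end{warn*}

\section{Quantum cohomology}
Let $X\subset\PP^{n+m}$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dotsc,d_m)$, with $d_i\geq 2$. We normalize the symplectic form so that its class is the hyperplane class $h$, and we set
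$$r:=\sum_i(d_i-1),\qquad N:=n+1-r,\qquad d:=\max_i d_i,\qquad \kappa:=\prod_i d_i^{d_i}.$$
Thus $c_1(X)=Nh$. Until Theorem \ref{main}, we assume that $X$ is Fano and is neither a projective space nor a quadric. This means that $N\geq1$ and $r\geq 2$, that is,
\begin{equation}\label{range}
1\leq N\leq n-1.
\end{equation}
The manifold $X$ is simply connected and contains a line, so it is monotone with minimal Chern number $N$.

\subsection{Quantum product}
We write $H^*(X,\QQ)=A\oplus V$, where $A$ is spanned by the powers of $h$ and $V$ is the primitive middle cohomology.
The monodromy of the family of complete intersections acts by symplectomorphisms. Since $V$ is spanned by vanishing cycles, the invariant subspace is $A$.

\begin{dfn}[Quantum connection]
Let $q$ and $u$ be variables of degrees $2N$ and $2$, and let $\star$ be the small quantum product. We set $\lambda:=\prod_i d_i!$ if $N=1$ and $\lambda:=0$ otherwise, and we define
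$$\eta:=h+\lambda q,\qquad \nabla:=uq\partial_q+\eta\,\star.$$
\end{dfn}

\begin{thm}[\cite{Giv,Hu,Ke}]\label{Givental}
The subspace $A[q]$ is a subalgebra, we have $\eta\star V=0$, and the unit satisfies
\begin{equation}\label{ode}
\nabla^{n+1}(1)=q\,b(\nabla)(1),\qquad b(D):=\prod_{i=1}^m\Big(d_i\prod_{j=1}^{d_i-1}(d_iD+ju)\Big).
\end{equation}
\end{thm}

Equation \eqref{ode} is Givental's. The vanishing of $\eta\star V$ holds for degree reasons when $N\geq2$. For $N=1$ we refer to \cite{Hu,Ke}; on the two surfaces, it also follows by summing over the $27$ or $16$ lines.

From now on, the coefficient field is $\FF:=\FF_p$, where $p$ is a prime large enough for all of the above to remain true and for $2\kappa N$ to be invertible. We put $\Lambda:=\FF[q^{\pm1}]$ and $QH:=H^*(X,\FF)\otimes\Lambda$.
At $u=0$, Equation \eqref{ode} reads $\eta^r(\eta^N-\kappa q)=0$.

\begin{dfn}[Idempotent and socle]
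Using quantum powers, we define
$$e:=\Big(\frac{\eta^N}{\kappa q}\Big)^r,\qquad \fs:=\frac{\eta^{r-1}(\eta^N-\kappa q)}{d_1\dotsm d_m}.$$
\end{dfn}

The class $e$ is an idempotent and $e\star QH\simeq\Lambda[\eta]/(\eta^N-\kappa q)$.
The class $\fs\in A[q]$ has degree $2n$ and is congruent to $\pt$ modulo $q$. Since $r\geq2$, we have
\begin{equation}\label{socle}
\eta\star\fs=0,\qquad V\star\fs=0,\qquad \fs\star\fs=0.
\end{equation}
In particular, $\Lambda\fs$ is an ideal.

\subsection{Curvature and Steenrod operations}
Any $\FF[u]$-linear operator $\nabla$ satisfying $\nabla q=q(\nabla+u)$ has a \textit{$p$-curvature}
$$\Psi:=\nabla^p-u^{p-1}\nabla=\prod_{j\in\FF}(\nabla+ju),$$
which commutes with $q$.

\begin{lem}\label{curv}
On $QH[u]$, we have $\Psi^r(\Psi^N-(\kappa q)^p)=0$.
\end{lem}

\begin{proof}
On $V$, we have $\Psi=0$. By induction on $l$, Equation \eqref{ode} gives
$$\prod_{j=0}^{l-1}(\nabla-ju)^{n+1}(1)=q^l\prod_{j=0}^{l-1}b(\nabla+ju)(1).$$
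For $l=p$, this is $\Psi^{n+1}(1)=(\kappa q)^p\Psi^r(1)$. We conclude because $\Psi$ commutes with $\nabla$ and $1,\nabla(1),\dotsc,\nabla^n(1)$ is a basis of $A[q,u]$.
\end{proof}

Let $\theta$ be a variable of degree one, so that $H^*(B\ZZ/p,\FF)=\FF[u]\langle\theta\rangle$.

\begin{thm}[Seidel--Wilkins, \cite{SW}]\label{SW}
Every even class $a\in H^*(X,\FF)[q]$ defines an $\FF[q,u]\langle\theta\rangle$-linear endomorphism $Q\Sigma_a$ of $H^*(X,\FF)[q,u]\langle\theta\rangle$, natural under symplectomorphisms. It commutes with $\nabla$, it reduces modulo $q$ to the cup product with the total Steenrod power of $a$, and $Q\Sigma_a\circ Q\Sigma_{a'}=Q\Sigma_{a\star a'}$.
\end{thm}

The total Steenrod powers of $h$ and $\pt$ are $h^p-u^{p-1}h$ and $\pm u^{n(p-1)}\pt$.
By monodromy invariance and parity, $Q\Sigma_\eta$ and $Q\Sigma_\fs$ preserve $A[q,u]$.

\begin{pro}\label{sigma}
We can write $Q\Sigma_\fs(1)=g\sigma$, where $g\in\FF(q,u)$ has $q$-adic valuation zero, and $\sigma\in A[q,u]$ is homogeneous with
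$$\sigma_{|u=0}\neq0\quad\textrm{and}\quad\deg\sigma\leq Np+C.$$
\end{pro}

\begin{proof}
Consider the truncated series
$$f:=\sum_{0\leq j<p/d}\frac{\prod_i(d_ij)!}{(j!)^{n+m+1}}\,q^ju^{-Nj}.$$
It satisfies $D^{n+1}f=q\,b(D)f$ for $D=uq\partial_q$. Indeed, the last term produces no error, because $b(\lfloor p/d\rfloor u)$ contains the factor $pu$.
Hence the linear form $\ell$ on $A[q,u^{\pm1}]$ defined by $\ell(\nabla^j(1))=D^jf$ for $0\leq j\leq n$ satisfies $\ell\circ\nabla=D\circ\ell$.
Write $\ell(a)=\int_X a\cup\sigma'(-u)$. As $\eta\,\star$ is self-adjoint, we get $\nabla\sigma'=0$.
The class $\sigma'$ has degree $2n$, it is congruent to $\pt$ modulo $q$, and its degree as a polynomial in $q$ is at most $p/2+n$.
Let $\sigma$ be its product with the smallest power of $u$ that clears denominators. It has the required properties, and $\Psi\sigma=0$.

We now work in $A\otimes\FF(q,u)$.
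At $q=0$, both $\Psi$ and $Q\Sigma_\eta$ become the cup product with $h^p-u^{p-1}h$, which has a single Jordan block. Therefore both endomorphisms are cyclic, and their kernels have dimension at most one.
By \eqref{socle}, the non-zero endomorphism $Q\Sigma_\fs$ has square zero and its image lies in $\ker Q\Sigma_\eta$. This image is thus a line.

By Lemma \ref{curv} and cyclicity, the non-zero eigenvalues of $\Psi$ are simple. Since $Q\Sigma_\fs$ is nilpotent and commutes with $\Psi$, it vanishes on the corresponding eigenvectors.
Its image is then a $\Psi$-stable line on which $\Psi$ is nilpotent, so it is spanned by $\sigma$.
Finally, neither $Q\Sigma_\fs(1)$ nor $\sigma$ vanishes at $q=0$.
\end{proof}

\section{Floer theory of iterates}
\subsection{Filtered complexes}\label{filtered}
We refer to \cite{Sh1} for the standard material in this subsection.
Let $K\colon S^1\times X\to\RR$ be a Hamiltonian with finitely many one-periodic orbits. We write $K^k(t,\cdot):=kK(kt,\cdot)$ for its iterates and $\overline K$ for a Hamiltonian generating the inverse path.
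A capped orbit has an action $\cA$ and a mean index $\Delta$.
We grade Floer complexes by $\deg:=n-\mu_{\mathrm{CZ}}$, so that the isomorphism $\PSS\colon QH\to HF(K)$ preserves degrees.
The differential raises the degree by one and lowers the action. Multiplication by $q$ lowers $\cA$ by $1$ and $\Delta$ by $2N$.

Fix an oriented submanifold $\Omega\subset X$ dual to $h$ and disjoint from the orbits. As a $\Lambda$-basis, we use the cappings whose intersection number with $\Omega$ is zero. A Floer trajectory $w$ is then counted with the weight $q^{w\cdot\Omega}$.

We denote by $CF(K)$ the complex of a small non-degenerate perturbation of $K$, and \textit{we give each generator the action and the mean index of the nearby capped orbit of $K$}.
The action spectrum is discrete, so the differential does not increase this action.
Trajectories of small energy stay near a single orbit \cite{GG2,SZ}. Hence the part of the differential that preserves the action is the sum of the local Floer differentials, and every trajectory meeting $\Omega$ lowers the action strictly.
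Contracting each local complex onto its cohomology, we obtain by homological perturbation a filtered homotopy equivalent complex
$$C(K)=\bigoplus_x HF^\loc(K,x)\otimes\Lambda.$$
By a \textit{generator} of $C(K)$, we mean an element of a homogeneous basis of some $HF^\loc(K,x)$, multiplied by a power of $q$.

The \textit{spectral invariant} $c(a,K)$ of a class $a\in QH$ is the smallest action of a cocycle representing $\PSS(a)$. We use the following facts.

\begin{itemize}
\item[(F1)] The function $c(\cdot,K)$ is ultrametric and $c(qa,K)=c(a,K)-1$. For $a\neq 0$ and a homogeneous $a'\in H^*(X,\FF)$, we have $c(a'\star a,K)\leq c(a,K)$, and the inequality is strict if $\deg a'>0$ \cite{GG1}.
\item[(F2)] For homogeneous $a\neq0$, the number $-c(a,\overline K)$ is the minimum of $c(a',K)$ over the classes $a'$ of degree $2n-\deg a$ with $\int_X a\star a'=1$ \cite{EP}.
\item[(F3)] The rank of $C(K)$ is $\dim H^*(X)$ plus twice the number of finite bars of its barcode. The length of each of them is a positive difference of two actions, and is at most $\gamma(K):=c(1,K)+c(1,\overline K)$ \cite{KS}.
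\item[(F4)] If $K^p$ has finitely many one-periodic orbits, then the total length of the finite bars satisfies $\beta_{\mathrm{tot}}(K^p)\geq p\,\beta_{\mathrm{tot}}(K)$ \cite{Sh1}.
\end{itemize}

\subsection{Levels}
\begin{assumption}\label{assump}
The Hamiltonian $H$ generates a diffeomorphism $\varphi$ with finitely many periodic points. All of them are fixed, and no eigenvalue of $d\varphi$ at a fixed point is a root of unity other than $1$.
\end{assumption}

The second sentence follows from the first after passing to an iterate. We keep Assumption \ref{assump} until the end of the paper, where it is shown to be contradictory.

For a fixed point $x$, we set $\alpha_x:=\Delta(x)/2N\in\RR/\ZZ$. We denote by $e^{2\pi i\rho_{x,j}}$, for $1\leq j\leq n_x$, the eigenvalues of the first kind of $d\varphi_x$ that lie on the unit circle and differ from $1$.

\begin{itemize}
\item[(F5)] Up to a shift of degrees, $HF^\loc(H^k,x)$ does not depend on $k\geq1$. A generator $y$ of $C(H^k)$ at $x$ has index
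\begin{equation}\label{index}
n-\deg y=\Delta(y)+s_y+\sum_{j=1}^{n_x}\big(1-2\{k\rho_{x,j}\}\big),
\end{equation}
where $\{\cdot\}$ is the fractional part, and the integers $s_y$ are independent of $k$ and satisfy $|s_y|+n_x\leq n$.
\end{itemize}
This is the persistence theorem \cite[Theorem 1.1]{GG2}, with the shift given by its proof; see also \cite{Sh1} for the coefficients. One splits off the unipotent part of $\varphi$, which contributes $s_y$, and applies the usual iteration formula to the non-degenerate part.
We take $p$ large enough for the local cohomologies of $H$ to have the same graded dimension over $\FF$ as over $\QQ$. The rank of $C(H^k)$ is then independent of $k$ and $p$.

\begin{dfn}[Level]
The \textit{level} of a fixed point $x$ is its augmented action $t(x):=\cA(x)-\Delta(x)/2N$, which does not depend on the capping. A generator near an iterate of $x$ is given the level $t(x)$.
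\end{dfn}

The index and the mean index differ by at most $n$. Hence a generator $y$ of level $t$ for $H^k$ satisfies
\begin{equation}\label{level}
kt\leq\cA(y)+\frac{\deg y}{2N}\leq kt+\frac nN.
\end{equation}
For large $k$, an operator that raises actions and degrees by bounded amounts therefore cannot raise the level.
We obtain subcomplexes $C^{\leq t}(H^k)$, quotients $C^{>t}(H^k)$, and graded pieces $\gr^tC(H^k)$. In each degree, their cohomology is Floer cohomology in an action window.

\subsection{Equivariant complexes}\label{equivariant}
Let $\Gamma:=\ZZ/p$. For a complex $W$ with a $\Gamma$-action, we denote by $W^\eq=W[u]\oplus\theta W[u]$ the usual periodic complex computing $H^*(\Gamma,W)$. The cup product of these complexes is $\FF[u]$-bilinear.

Fix $k$, and perturb $H^k$ so that its $p$-th iterate is non-degenerate too. We recall the constructions of \cite{SZ}, extended to monotone manifolds in \cite{Sh1}.
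One chooses a $\Gamma$-invariant Morse function on $S^\infty$, and a family of loops of almost complex structures parametrized by $S^\infty$ that is equivariant for the rotation of loops.
Let $\wt E$ be generated by pairs consisting of a critical point on $S^\infty$ and a generator of $CF(H^{kp})$, graded by the sum of the degrees. Its differential counts gradient lines in $S^\infty$ coupled with Floer cylinders.
The group $\Gamma$ acts freely on $\wt E$, so that $\wt E^\eq$ is equivalent to the invariant subcomplex used in \cite{SZ}.
Since $S^\infty$ is contractible, $\wt E$ is filtered homotopy equivalent to $CF(H^{kp})$, and the same holds for the local complexes.

Represent a class $a\in H^*(X,\FF)$ by a pseudocycle. Consider the surface $\CC-\{z^p=1\}$, with inputs $H^k$ at the roots of unity and output $H^{kp}$ at infinity. We count solutions of the Floer equation on it, coupled with half gradient lines in $S^\infty$, that send $0$ to the pseudocycle. This gives an equivariant chain map
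$$\wt\Pi_a\colon CF(H^k)^{\otimes p}\to\wt E$$
which does not increase the action. For a homogeneous cocycle $x$, we let $\Pi(a,x)\in H(\wt E^\eq)$ be the class of $\wt\Pi_a(x^{\otimes p})$.
The same count on $\CC$, without inputs, defines the equivariant PSS map $a\mapsto\Phi(a)$, which reduces to $\PSS$ at $u=\theta=0$.
We extend both maps linearly in $q,u,\theta$.

Gluing PSS discs to the $p$ inputs, and then stretching the neck along a large circle, gives the usual compatibility (see \cite[Section 6]{Wil})
\begin{equation}\label{gluing}
\Pi(1,x)=\Phi\big(Q\Sigma_{a}(1)\big)\qquad\textrm{if $x$ represents $\PSS(a)$.}
\end{equation}

\begin{thm}[Shelukhin--Zhao, \cite{SZ,Sh1}]\label{SZ}
Invert $u$, and filter the equivariant complexes by the action of the perturbed Hamiltonian. On the cohomology of the associated graded complexes, $\wt\Pi_1$ is a direct sum of local isomorphisms, one for each orbit of the perturbation of $H^k$.
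\end{thm}

For large $k$, the complex $\wt E$ is filtered by levels. Moreover, by \eqref{level}, if all the inputs of $\wt\Pi_a$ have level at most $t$, then so does the output, and the output has level less than $t$ as soon as one of the inputs does. Thus $\Pi(a,x)$ is also defined in $H(\gr^t\wt E^\eq)$ for a cocycle $x$ of $\gr^tCF(H^k)$.

\subsection{The connection}
\begin{pro}\label{connection}
The complex $\wt E^\eq$ has a chain endomorphism $\nabla=uq\partial_q+\iota$ of degree two with the following properties.
\begin{enumerate}
\item The map $\iota$ is $\Lambda[u]$-linear and lowers the action strictly. At $u=\theta=0$, it is the quantum cap product with $\eta$.
\item The map $\Phi\colon QH[u]\to H(\wt E^\eq)$ commutes with $\nabla$.
\item For large $k$, the operator $\nabla$ preserves the filtration by levels. If $x$ is a homogeneous cocycle of $\gr^tCF(H^k)$, then the maps $\Pi(\cdot,x)$ and $\theta\,\Pi(\cdot,x)$ from $QH[u]$ to $H(\gr^t\wt E^\eq)$ commute with $\nabla$.
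\end{enumerate}
\end{pro}

\begin{proof}
Let $\DD$ be the disc obtained by adding a circle at infinity to $\CC$. We cut it equivariantly into $p$ sectors along rays from $0$ that avoid the $p$-th roots of unity. Let $C_*(\DD)$ be the cellular complex, placed in non-positive degrees. Let $B\subset C_*(\DD)$ be the subcomplex spanned by the cells of the circle and by the fundamental chain $[\DD]$.
All the moduli spaces below have dimension at most one. They are regular for generic equivariant data because $\Gamma$ acts freely on $S^\infty$. By monotonicity, sphere bubbles occur only where we mention them.

For a cell $c$ of the circle, let $\mu(c)$ be the endomorphism of $\wt E$ counting the parametrized solutions $w$ used for the differential, together with a point $\tau\in c$ such that $w(0,\tau)\in\Omega$.
The ends of the one-dimensional spaces come from breaking and from $\tau\in\partial c$. Hence $\mu$ is an equivariant chain map.
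The sum over all the arcs counts each rigid trajectory with the multiplicity $w\cdot\Omega$, which is its exponent of $q$. In other words, $\mu(\partial[\DD])$ is the commutator of the differential with $q\partial_q$.
Setting $\mu([\DD]):=q\partial_q$, we obtain an $\FF$-linear equivariant chain map
$$\mu\colon B\otimes\wt E\to\wt E.$$

Let $v$ be a vertex of the circle and $c$ the arc joining it to its image under the generator of $\Gamma$. The translates of $c$ add up to the circle, so there is a cocycle
$$\zeta=v\pm\theta c+u[\DD]\in B^\eq.$$
Here the generator of $\Gamma$ is chosen to make the last sign positive, as it is in Theorem \ref{SW}.
We define
$$\nabla:=\mu(\zeta\cup\cdot)+\lambda q.$$
Property (1) holds because the trajectories counted by $\mu(v)$ and $\mu(c)$ meet $\Omega$. The first assertion in (3) follows from \eqref{level}.

Next, fix $a\in H^*(X,\FF)$ and $x$ as in (3). We extend $c\mapsto\mu(c)\wt\Pi_a(x^{\otimes p})$ from $B$ to an equivariant chain map $\nu\colon C_*(\DD)\to\gr^t\wt E$, as follows.
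\begin{itemize}
\item On the vertex $0$, we set $\nu([0]):=\wt\Pi_{h\star a}(x^{\otimes p})$.
\item On a ray, $\nu$ counts the solutions defining $\wt\Pi_a(x^{\otimes p})$ with an additional point on the ray that is mapped to $\Omega$.
\item On a sector, we use the same count, and we add $\wt\Pi_a(x\otimes\dotsm\otimes q\partial_qx\otimes\dotsm\otimes x)$, with the derivative at the input contained in that sector.
\end{itemize}
Apart from breaking, the one-dimensional spaces have three kinds of ends.
First, the additional point may reach a ray bounding its sector, or the circle at infinity. This gives the value of $\nu$ on the corresponding boundary cell.
Second, it may tend to $0$ along a ray. A sphere, possibly constant, then splits off and carries the two constraints $a$ and $\Omega$. Taking the almost complex structure at $0$ independent of the parameter, the attaching points of these spheres form pseudocycles representing $h\star a$, and we get $\nu([0])$. For a sector, this degeneration has codimension two.
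Third, the point may escape to the input contained in its sector. This applies the commutator of the differential with $q\partial_q$ to that input. Since $x$ is a cocycle, this contribution is cancelled by the differential of the added term.
Thus $\nu$ is a chain map. By the Leibniz rule, its values on the sectors add up to $q\partial_q\wt\Pi_a(x^{\otimes p})$, so it does extend the given map on $B$.

As $\DD$ is contractible, the augmentation identifies $H^0(C_*(\DD)^\eq)$ with $\FF$. Hence $\zeta$ is cohomologous to $[0]$. Applying $\nu$, we get
$$\nabla\Pi(a,x)=\Pi(\eta\star a,x).$$
By the Leibniz rule, $\Pi(\cdot,x)$ commutes with $\nabla$. So does multiplication by $\theta$ on cohomology, because $\nabla$ is defined by a cup product. This proves (3). The same argument without inputs proves (2).
\end{proof}

\begin{nt}\label{model}
We contract each local complex of $\wt E$ onto its cohomology, and we transfer the rest of the structure by homological perturbation. The series involved are finite, because $\wt E^\eq$ has finitely many generators of a given degree with action below a given bound. We obtain a complex
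$$E=C(H^{kp})[u]\oplus\theta\,C(H^{kp})[u],$$
free over $\Lambda[u]$ of rank independent of $k$ and $p$. It is filtered by the action, for which $u$ and $\theta$ have weight zero, and by levels if $k$ is large.
The complex $E/uE$ is an extension of two copies of $C(H^{kp})$, and $\nabla$ induces the cap product with $\eta$ on the cohomology of both.
Local trajectories avoid $\Omega$, so the contraction commutes with $q\partial_q$. Therefore we still have $\nabla=uq\partial_q+\iota$ on $E$, with $\iota$ lowering the action strictly.
\end{nt}

\section{Pseudo-rotations}
In this section, we show that the differential of $C(H^k)$ vanishes.

\subsection{Ranks}
\begin{lem}\label{ranks}
Let $k$ be large and let $t$ be a real number.
\begin{enumerate}
\item Over $\FF(q,u)$, the space $H(\gr^tE)$ is spanned by the classes $\Pi(1,x)$ and $\theta\,\Pi(1,x)$.
\item We have $\dim_\Lambda H(C^{>t}(H^k))\leq\dim_\Lambda H(C^{>t}(H^{kp}))$. If equality holds, then $H(E^{>t})$ has no $u$-torsion.
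\end{enumerate}
Moreover, $H(E)$ has rank $2\dim H^*(X)$ for every $k\geq1$.
\end{lem}

\begin{proof}
Ranks can be computed over the complete field $\FF(u)((q))$.
For a finite complex $Y$ over $\Lambda$, the cohomology of $(Y^{\otimes p})^\eq$ over this field has the basis $x_i^{\otimes p},\theta x_i^{\otimes p}$, where the $x_i$ represent a homogeneous basis of $H(Y)$. This description is natural in $Y$, see \cite{SZ}.

By Theorem \ref{SZ} and the spectral sequence of the action filtration, $\wt\Pi_1$ induces an isomorphism from this space to $H(E^{\leq t})$ for $Y=CF^{\leq t}(H^k)$. The same holds for the whole complex, whatever $k$ is.
For a subcomplex $Y'\subset Y$, the tensors having some but not all of their factors in $Y'$ form a free $\Gamma$-module, which disappears when $u$ is inverted. The five lemma now gives (1).
The long exact sequence of $E^{\leq t}\subset E$ gives the equality in
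$$2\dim_\Lambda H(C^{>t}(H^k))=\operatorname{rk}H(E^{>t})\leq\dim_\Lambda H(E^{>t}/u)\leq2\dim_\Lambda H(C^{>t}(H^{kp})).$$
The first inequality is an equality exactly when there is no $u$-torsion.
\end{proof}

\subsection{Levels above the idempotent}
\begin{lem}\label{nilp}
There is a constant $C_0$ with the following property. If $k$ is large and the level $t$ satisfies
$$kpt>-c(e,\overline H^{kp})+C_0,$$
then the $p$-curvature of $H(\gr^tE)\otimes\FF(q,u)$ is nilpotent.
\end{lem}

\begin{proof}
Put $K:=H^{kp}$. We first show that $e$ acts as zero on $H(\gr^tC(K))$, following \cite{EP,Sh1}.
If $a$ has degree $2n$ and $\int_Xe\star a=1$, then $e\star a$ is a non-zero multiple of $\eta^n\star e$. Hence $e$ is a multiple of $q^{-n}\eta^{Nn-n}\star e\star a$. By (F1) and (F2), we obtain
$$c(e,K)+c(e,\overline K)\leq C.$$
This sum is also bounded below, by the triangle inequality and $e\star e=e$.

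Choose cocycles of minimal action representing $e$ for $\overline K$ and for $K$. By associativity, taking the pair-of-pants product with the first and then with the second is the cap product with $e$, up to a bounded shift of action windows.
In degree $i$, the group $H(\gr^tC(K))$ is the Floer cohomology of any sufficiently wide bounded window $I$ around $kpt-i/2N$.
The action of $e$ thus factors through the Floer cohomology of the zero Hamiltonian in degree $i$ and in the window $I+c(e,\overline K)$. This group vanishes unless the window meets $-i/2N+[0,n/N]$. This is excluded by a suitable choice of $C_0$.

Consequently, $\eta$ is nilpotent on $H(\gr^tC(K))$, and $\Psi$ is nilpotent on $H(\gr^tE/u)$. The reduction modulo $u$ of the free part of $H(\gr^tE)$ is a subquotient of the latter space. The eigenvalues of $\Psi$ on $H(\gr^tE)\otimes\FF(q,u)$ therefore have positive $u$-adic valuation.

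On the other hand, by Proposition \ref{connection} and Lemma \ref{ranks}, this connection is a quotient of a direct sum of copies of the quantum connection. By Lemma \ref{curv}, a non-zero eigenvalue is an $N$-th root of $(\kappa q)^p$, and so has valuation zero.
\end{proof}

\subsection{Passage to characteristic zero}
Set $L:=(8d)^{\#\mathrm{Fix}(\varphi)}$. For each large prime $p$, we choose an integer $k=k(p)$ as follows.
For fixed $l$ and $t$, the bounded sequence $\dim_\Lambda H(C^{>t}(H^{lp^j}))$ is eventually non-decreasing in $j$ by Lemma \ref{ranks}, hence eventually constant.
We take $j$ so that $p^j$ is large, and so that all these sequences have become constant for $l\leq L$, both for $H$ and for $\overline H$.
By Dirichlet's theorem, there is an $l\leq L$ such that $k:=lp^j$ satisfies
\begin{equation}\label{Dirichlet}
\operatorname{dist}(k\alpha_x,\ZZ)\leq\frac1{8d}\qquad\textrm{for every fixed point $x$.}
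\end{equation}

\begin{pro}\label{gamma}
We have $\gamma(H^{kp})\leq C$ for infinitely many primes $p$, where $k=k(p)$.
\end{pro}

\begin{proof}
Fix a non-principal ultrafilter on the set of primes. The words `almost all' refer to it. The ultraproduct $\KK$ of the fields $\FF_p$ has characteristic zero.
Let $Y_p$ be the quotient of $E$ formed by the levels that satisfy the inequality of Lemma \ref{nilp}, and let $z_p\in Y_p$ be a cocycle representing the image of $\Phi(1)$. By the choice of $k$, the module $H(Y_p)$ has no $u$-torsion.

\smallskip
\noindent\textit{Step 1: the limit.}
We multiply each basis element $y$ of $C(H^{kp})$ by the power $q^{m_y}$ that brings its degree into $[0,2N)$. If $y$ lies at $x$, then $m_y$ differs from $kp\Delta(x)/2N$ by a bounded amount. By \eqref{Dirichlet}, it is congruent modulo $p$ to an integer of absolute value at most $p/8d+C$.
Hence its class in $\KK$ satisfies
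\begin{equation}\label{exponents}
d_i(m_y+s)+j\neq0\qquad\textrm{for all $s\in\ZZ$ and $0<j<d_i$.}
\end{equation}
Indeed, for large $p$, the left-hand side is represented by an integer of absolute value less than $p$ that is not divisible by $d_i$.

The number of basis elements of $Y_p$, their degrees and their levels are the same for almost all $p$. Taking the ultraproduct of the matrices of the differential and of $\nabla$, one power of $u$ at a time, we obtain a finite free graded complex $Y$ over $\KK[q^{\pm1}][[u]]$. It has a connection, a filtration by levels, and a cocycle $z$.
By Proposition \ref{connection}, the class of $z$ satisfies \eqref{ode}.
The module $H(Y)$ has no $u$-torsion, since this amounts to the equalities $\dim H(Y/u^j)=j\dim H(Y/u)$ for all $j$.

Now invert $u$ and put $\xi:=q/u^N$. In each degree, we get a finite-dimensional vector space over $\KK((\xi^{-1}))$ with a connection $\delta:=\nabla/u$ along $\xi\partial_\xi$.

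\smallskip
\noindent\textit{Step 2: each level is a regular connection on $\mathbb{G}_m$.}
By \eqref{level}, the actions of two basis elements of the same level differ by at most $C$. The differential and $\nabla$ are homogeneous and do not increase the action. Hence their matrices on $\gr^tY_p$ are Laurent polynomials in $\xi$ of degree bounded independently of $p$.
Thus $\gr^tY$ comes from a complex of algebraic connections on $\mathbb{G}_{m,\KK}$, whose cohomology in degree zero we denote by $M_t$.

In each term of this complex, the monomials of action at most $kpt$ span a lattice at $\xi=0$ that is stable under $\delta$. Since $\iota$ lowers the action strictly, the residue is triangular, and its diagonal entries lie in the sets $m_y+\ZZ$.
These properties pass to the limit. Therefore $M_t$ is regular singular at $0$, with exponents among the $m_y$ modulo $\ZZ$.

Choose a cyclic vector of $M_t$ over $\KK(\xi)$. Only finitely many elements of $\KK$ are involved, so for almost all $p$ it specializes to a cyclic vector of the corresponding connection over $\FF_p(\xi)$, and the coefficients of its differential equation keep the same orders at infinity.
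In characteristic $p$, a cyclic connection with nilpotent $p$-curvature satisfies Fuchs' condition \cite[Section 11]{Katz}. By Lemma \ref{nilp}, $M_t$ is therefore regular singular at infinity too.
A regular connection on $\mathbb{G}_m$ in characteristic zero is isomorphic, after extending the constants, to $\xi\partial_\xi$ plus a constant matrix. So the exponents of $\delta$ at infinity are also among the $m_y$ modulo $\ZZ$.

\smallskip
\noindent\textit{Step 3: the unit vanishes.}
The space $H^0(Y[u^{-1}])$ is an iterated extension of subquotients of the $M_t\otimes\KK((\xi^{-1}))$. It thus contains a $\delta$-stable lattice $\mathcal{L}$ such that the eigenvalues of $\delta$ on $\mathcal{L}/\xi^{-1}\mathcal{L}$ lie in the sets $m_y+\ZZ$.
Writing $b_1:=b_{|u=1}$, Equation \eqref{ode} becomes
$$\delta^{n+1}[z]=\xi\,b_1(\delta)[z].$$
By \eqref{exponents}, the operator $b_1(\delta)$ is invertible on every $\xi^s\mathcal{L}/\xi^{s-1}\mathcal{L}$.
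If $[z]$ belonged to $\xi^s\mathcal{L}$ but not to $\xi^{s-1}\mathcal{L}$, then the left-hand side would lie in $\xi^s\mathcal{L}$ and the right-hand side would not. Hence $[z]=0$ after inverting $u$, and so $[z]=0$ in $H(Y)$.

We reduce modulo $u$ and $\theta$. For almost all $p$, the class $\PSS(1)$ is represented in the levels that fail the inequality of Lemma \ref{nilp}. By \eqref{level}, we get
$$c(1,H^{kp})\leq-c(e,\overline H^{kp})+C.$$
The same holds with $H$ and $\overline H$ exchanged. We add the two inequalities and use the lower bound on $c(e,H^{kp})+c(e,\overline H^{kp})$.
\end{proof}

We say that a fixed point is \textit{visible} if its local Floer cohomology over $\QQ$ is non-zero.

\begin{thm}\label{perfect}
For every large prime $p$ and every $k\geq1$, the differentials of $C(H^k)$ and of $E$ vanish. All the visible fixed points have the same level.
\end{thm}

\begin{proof}
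Take $p$ and $k=lp^j$ as in Proposition \ref{gamma}. The number of bars is bounded, so (F3) and (F4) give $p^{j+1}\beta_{\mathrm{tot}}(H^l)\leq C$.
For $l\leq L$, the positive differences of actions of $H^l$ are bounded below independently of $p$. Hence $H^l$ has no finite bar once $p$ is large enough, and $C(H^l)$ has rank $\dim H^*(X)$.
This rank is independent of the iterate and of the large prime, so the differential of $C(H^k)$ always vanishes. The differential of $E$ then vanishes by the last assertion of Lemma \ref{ranks}.

By (F1) and (F2), the spectral invariant of any non-zero homogeneous class of degree in $[0,2N)$ lies between $-c(1,\overline K)-C$ and $c(1,K)+C$. We apply this to the generators for the Hamiltonians $K=H^{kp}$ of Proposition \ref{gamma}. By \eqref{level}, the levels of two visible points differ by at most $C/kp$, so they are equal.
\end{proof}

\section{Complete intersections}
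Adding a constant to $H$, we assume that the visible points have level zero. A generator $y$ of $C(H^k)$ at $x$ then satisfies
\begin{equation}\label{action}
\cA(y)=\frac{\Delta(y)}{2N}\equiv k\alpha_x \pmod \ZZ,\qquad \cA(y)\geq-\frac{\deg y}{2N}.
\end{equation}

\subsection{The spectral invariant of the socle}
\begin{pro}\label{bound}
For every large prime $p$ and every $k\geq1$, we have
$$c(\fs,H^k)\geq-\frac12-\frac Cp,$$
and similarly for $\overline H$.
\end{pro}

\begin{proof}
Let $x$ be a cocycle of minimal action representing $\PSS(\fs)$. By Theorem \ref{perfect}, we have $H(E)=E$. Equation \eqref{gluing} and Proposition \ref{sigma} give the equality
$$\Pi(1,x)=g\,\Phi(\sigma)$$
in $E\otimes\FF(q,u)$. The left-hand side has action at most $p\,c(\fs,H^k)$. Multiplication by $g$ preserves the action, because $g$ has $q$-adic valuation zero. Setting $u=\theta=0$ in $\Phi(\sigma)$ can only decrease the action, so that
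$$c(\sigma_{|u=0},H^{kp})\leq p\,c(\fs,H^k).$$
The class $\sigma_{|u=0}$ is non-zero and has degree at most $Np+C$. By \eqref{action}, its spectral invariant is at least $-p/2-C$.
\end{proof}

\subsection{Extreme generators}
\begin{cor}\label{extreme}
Let $k\geq1$ be such that $k\alpha_x\neq\frac12$ in $\RR/\ZZ$ for every visible point $x$. Consider the generators of $C(H^k)$ with action in $(-\frac12,\frac12)$.
\begin{enumerate}
\item Their actions are not all equal.
\item The largest action is attained by a single generator, which has degree $0$.
\item The smallest action is attained by a generator of degree $2n$.
\end{enumerate}
\end{cor}

\begin{proof}
The statement does not depend on the large prime $p$. We choose it so that no action is within distance $C/p$ of $\frac12+\ZZ$, and we abbreviate $c(\cdot,H^k)$ to $c$.
By Proposition \ref{bound}, both $c(\fs)$ and $c(\fs,\overline H^k)$ exceed $-\frac12$.
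By (F2), there is a class $z$ of degree zero with $\int_X\fs\star z=1$ and $c(z)<\frac12$. Since $\Lambda\fs$ is an ideal, we have $\fs\star z=\fs$.

Let $a\in H^*(X,\FF)$ be homogeneous and non-zero, and choose $a'$ with $a'\cup a=\pt$. Then $a'\star a=\fs+qw$ with $w\in H^*(X,\FF)[q]$, and
$$c(qw\star z)\leq c(z)-1<c(\fs).$$
Hence $c(a'\star a\star z)=c(\fs)$, and (F1) gives
$$-\tfrac12<c(\fs)\leq c(a\star z)\leq c(z)<\tfrac12,$$
with $c(a\star z)<c(z)$ if $\deg a>0$. In particular, $c(\fs)<c(z)$, which proves (1).

It follows that a homogeneous sum $\sum_jq^ja_j\star z$, with $a_j\in H^*(X,\FF)$, has spectral invariant $c(a_j\star z)-j$, where $j$ is the smallest index such that $a_j\neq0$. Thus multiplication by $z$ is injective, hence bijective.
A generator with action in $(-\frac12,\frac12)$ is therefore such a sum with smallest index $0$, and its action lies in $[c(\fs),c(z)]$.
If its action is $c(z)$, then $a_0$ is a scalar and the generator has degree zero. Two such generators would have a non-trivial linear combination of smaller action, which is impossible. This proves (2).
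Finally, $c(\fs)$ is the action of a generator of degree $\deg\fs=2n$.
\end{proof}

\subsection{The Conley conjecture}\label{last}
\begin{thm}\label{main}
Let $X$ be a smooth complete intersection of positive dimension in a complex projective space. Then $X$ has a Hamiltonian diffeomorphism with finitely many periodic points if and only if it is a projective space or a quadric.
In particular, the Conley conjecture holds for every smooth complete intersection of two or more quadrics.
\end{thm}

\begin{proof}
Projective spaces and quadrics carry Hamiltonian torus actions with isolated fixed points, and a topological generator of the torus has no other periodic point.
If $N\leq0$, the Conley conjecture holds by \cite{GG3}.
It remains to show that \eqref{range} and Assumption \ref{assump} are incompatible.

Let $T$ be the closed subgroup of a torus generated by the point $\tau$ with coordinates $\alpha_x$ and $\rho_{x,j}$, where $x$ runs over the visible points. Replacing $\varphi$ with an iterate, we may assume that $T$ is connected. The positive multiples of $\tau$ are dense in $T$.
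The coordinates define linear forms on the Lie algebra of $T$, which we denote by the same letters.
The forms $\rho_{x,j}$ are non-zero by Assumption \ref{assump}. The forms $\alpha_x$ are not all zero, since otherwise all the actions would be integers, contradicting Corollary \ref{extreme}(1).

Choose a vector $v_0$ in the Lie algebra at which no $\rho_{x,j}$ vanishes, and at which distinct forms among $0$ and the $\alpha_x$ take distinct values. Up to changing its sign, there is a visible point $x_0$ with
$$\alpha_{x_0}(v_0)=\max_x|\alpha_x(v_0)|=:a>0.$$
We abbreviate $\alpha:=\alpha_{x_0}$ and $\rho_j:=\rho_{x_0,j}$. We apply Corollary \ref{extreme} to integers $k$ such that $k\tau=\exp(v)$, with $v$ close to a point $sv_0$.

First, let $s>0$ be small. The actions in $(-\frac12,\frac12)$ are the numbers $\alpha_x(v)$, and the largest one is $\alpha(v)$.
By Corollary \ref{extreme}(2), no other visible point has the form $\alpha$, the local cohomology at $x_0$ is one-dimensional, and its generator $y$ of action $\alpha(v)$ has degree zero. Equations \eqref{index} and \eqref{action} give
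$$n=2N\alpha(v)+s_y+\sum_j\big(1-2\{\rho_j(v)\}\big).$$
The term $2N\alpha(v)$ is small, and the $j$-th summand is close to the sign of $\rho_j(v_0)$. As $s_y+n_{x_0}\leq n$, we must have $s_y+n_{x_0}=n$ and $\rho_j(v_0)>0$ for all $j$.
The equation then reduces to $N\alpha(v)=\sum_j\rho_j(v)$. The admissible vectors $v$ are dense near $sv_0$, so we obtain the equality of linear forms
$$N\alpha=\sum_j\rho_j.$$

Second, let $s$ be slightly larger than $1/2a$. The action in $(-\frac12,\frac12)$ at $x_0$ is now $\alpha(v)-1$, which is slightly larger than $-\frac12$.
At a point $x$ with $|\alpha_x(v_0)|<a$, it is $\alpha_x(v)$, which stays away from $\pm\frac12$. At a point with $\alpha_x(v_0)=-a$, it is slightly smaller than $\frac12$.
Thus the generator at $x_0$ is the only one of smallest action. By Corollary \ref{extreme}(3), it has degree $2n$, and \eqref{index} gives
\begin{eqnarray*}
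-n & = & 2N\big(\alpha(v)-1\big)+n-2\sum_j\{\rho_j(v)\}\\
& = & n-2N+2\sum_j\lfloor\rho_j(v)\rfloor\\
& \geq & n-2N,
\end{eqnarray*}
because all the numbers $\rho_j(v)$ are positive. Hence $N\geq n$, which contradicts \eqref{range}.
\end{proof}

\end{document}
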